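\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\cH{{\cal H}}
\def\cD{{\cal D}}
\def\cV{{\cal V}}
\def\cE{{\cal E}}
\def\om{\omega}
\def\ph{\varphi}
\def\inj{{\rm inj}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lm}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{df}[theo]{Definition}

\title{On the multiplicity of the spectral gap\\ of surfaces and of conductance networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the multiplicity of the first positive eigenvalue of a Laplace
operator without any ellipticity or curvature assumption. For an arbitrary
Riemannian metric on a closed orientable surface of genus $g$, it is at most
$Cg/(\log g)^2$, and hence sublinear in the genus. For a connected graph of
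bounded degree with $n$ vertices and arbitrary conductances, it is at most
$Cn/(\log n)^2$.
\end{abstract}

\section{Introduction}

We consider Brownian motion on a closed surface and reversible random walks on a
finite graph, and we ask how degenerate their first positive eigenvalue can be.
Since the work of Besson~\cite{Be}, the general upper bounds on surfaces have been
linear in the genus. Our main purpose is to show that the multiplicity is
sublinear in the genus, uniformly over all metrics.

Earlier sublinear bounds~\cite{JTYZZ,LM} estimate the trace of a transition kernel
and need control of the local geometry. Fontes and Mathieu~\cite{FM} showed, for
random conductances, what happens to this trace when ellipticity fails: it may be
dominated by traps. In Section~5 of their paper they get past this obstacle by
computing the trace with eigenvectors measured on the good sites only. Our approach
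to multiplicities is loosely analogous. As there is no percolation cluster to tell us which
sites are good, we let the eigenspace select them.

This is done in Section~\ref{sec:trace}, where the multiplicity is written as the
total mass of a measure $\nu$ that gives no weight to a region in which all
eigenfunctions are proportional. In Section~\ref{sec:graph} we show that each bond
of a graph carries little mass. The resulting bound (Theorem~\ref{t:graph})
improves the $n/\log\log n$ of~\cite{JTYZZ} to $n/(\log n)^2$ and allows arbitrary
conductances. In Section~\ref{sec:surf} we cut a surface into $O(g)$ discs and
necks, which play the role of the bonds, and obtain our main result,
Theorem~\ref{t:surf}.

Sections~\ref{sec:graph} and~\ref{sec:surf} both rest on Section~\ref{sec:trace}
and are logically independent of each other. Earlier work is discussed in the
remarks that follow the statements.

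\section{A trace formula for the multiplicity}
\label{sec:trace}

We treat two settings together. In each, $\cH(\cdot,\cdot)$ is a symmetric bilinear
form on real functions, and we write $\cH(f)=\cH(f,f)$.

\medskip
\noindent{\bf Graphs.} Take a finite connected graph with maximal degree
$\Delta\geq1$ and conductances $\om(x,x')=\om(x',x)>0$ on its bonds. Let
$$
Hf(x)=W(x)f(x)-\sum_{x'\sim x}\om(x,x')f(x'),\qquad \cH(f,k)=\sum_x k(x)Hf(x),
$$
where $W$ is any real function such that $H$ has exactly one negative eigenvalue,
counted with multiplicity.

\medskip
\noindent{\bf Surfaces.} Take a closed connected surface $\Sigma$ with a smooth
Riemannian metric, and let $\lambda$ be the first positive eigenvalue of its
Laplacian. On $H^1(\Sigma)$, let
$$
\cH(f,k)=\int\nabla f\cdot\nabla k\;d{\rm vol}-\lambda\int fk\;d{\rm vol}.
$$

In both cases,
\begin{equation}
\label{index}
\cH \mbox{ is not negative definite on any subspace of dimension two.}
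\end{equation}
We want to bound the dimension $m$ of $\cV=\{f:\cH(f,\cdot)=0\}$.

Let $F=(f_1,\dots,f_m)$ be any $m$-tuple of elements of $\cV$. For $a\in\R^m$ put
$$
\ph=|F|,\qquad u=F/\ph,\qquad f_a=a\cdot F,\qquad v_a=a\cdot u,
$$
where $u$ is an arbitrary fixed unit vector on $\{\ph=0\}$. We attach to $F$ a
Dirichlet form $\cD$ and a measure $\nu$. On a graph,
\begin{align*}
\cD(y)&=\sum_{{\rm bonds}\ \{x,x'\}}\om(x,x')\ph(x)\ph(x')\,|y(x)-y(x')|^2,\\
\nu(x)&=\frac12\sum_{x'\sim x}\om(x,x')\ph(x)\ph(x')\,|u(x)-u(x')|^2 .
\end{align*}
On a surface,
$$
\cD(y)=\int_{\ph>0}\ph^2|\nabla y|^2\,d{\rm vol},\qquad
d\nu={\bf 1}_{\ph>0}\,\ph^2|\nabla u|^2\,d{\rm vol}.
$$
The total mass of $\nu$ is $\cE(F):=\cD(u)$.

On a graph every function is called {\em admissible}. On a surface, $y$ is
admissible if it is bounded and locally Lipschitz on $\{\ph>0\}$ and
$\ph|\nabla y|$ is bounded. Then $\ph y$ and $Fy$ are Lipschitz on $\Sigma$. Since
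$\ph|\nabla u|\leq|\nabla F|$, any Lipschitz function of $(z,u(z))$ is admissible.
For admissible $y$,
\begin{equation}
\label{ground}
\cH(\ph,\ph y)=-\int y\,d\nu,\qquad \cH(\ph y)=\cD(y)-\int y^2\,d\nu .
\end{equation}
To get the first identity, subtract $\sum_i\cH(f_i,f_iy)=0$ from its left-hand side.
On a surface one uses $|\nabla F|^2=|\nabla\ph|^2+\ph^2|\nabla u|^2$, and on a
graph $1-u(x)\cdot u(x')=\frac12|u(x)-u(x')|^2$. The second identity follows from
the first and from $\cH(\ph y)=\cD(y)+\cH(\ph,\ph y^2)$. In particular,
\begin{equation}
\label{two}
\cH(\ph)=-\cE(F),\qquad \cD(v_a)=\int v_a^2\,d\nu .
\end{equation}
Note that $\cE(F)$ is the trace of the quadratic form $a\mapsto\int v_a^2\,d\nu$.

\begin{lm}
\label{l:trace}
Let $j=\Delta$ for a graph and $j=1$ for a surface, and assume that
$\ell:=m-j\geq1$. Then $F$ can be chosen so that
\begin{equation}
\label{iso}
\cE(F)=\ell,\qquad \cD(v_a)=\int v_a^2\,d\nu\leq|a|^2\quad\mbox{for all }a\in\R^m.
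\end{equation}
For this choice, and for every $k$,
\begin{equation}
\label{pos}
\widetilde\cH(k):=\cH(k)+\frac1\ell\,\cH(\ph,k)^2\geq0 .
\end{equation}
\end{lm}

\begin{rmk}
The measure $\nu$ is loosely analogous to the counting measure on the good cluster of~\cite{FM}.
Formula~(\ref{ground}) is the usual ground state transform. Choosing a basis by a
determinant optimization is familiar from Forster's isotropic position~\cite{Fo}.
The normalized map $u$ was used to localize eigenfunctions in~\cite{LOT}. Our proof
of~(\ref{rank}) for graphs is a version of an argument of van der Holst,
see~\cite{HLS}.
\end{rmk}

\noindent{\bf Proof of Lemma~\ref{l:trace}.} We check below that
\begin{equation}
\label{rank}
\cE(F)=0\quad\Longrightarrow\quad\dim{\rm span}(f_1,\dots,f_m)\leq j .
\end{equation}
For any $m\times m$ matrix $A$ we have $|AF|=\ph|Au|$. So (\ref{ground})
and~(\ref{two}) give
\begin{equation}
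\label{mono}
\cE(AF)=-\cH(\ph|Au|)\leq\int|Au|^2\,d\nu .
\end{equation}
In particular, a contraction does not increase $\cE$.

Fix a basis $F^0$ of $\cV$. For a matrix $T$ of rank larger than $j$, with singular
values $s_1\geq\dots\geq s_m$, set
$$
J(T)=\frac{(s_{j+1}\cdots s_m)^{2/\ell}}{\cE(TF^0)} .
$$
The denominator is positive by~(\ref{rank}), and it is continuous in $T$. (On a
surface, $T\mapsto|TF^0|$ is continuous into $H^1$ by dominated convergence, since
$\nabla(TF^0)=0$ almost everywhere on $\{TF^0=0\}$.) The function $J$ is invariant
under scaling. Lowering $s_1,\dots,s_j$ to the value $s_{j+1}$ amounts to
multiplying $T$ on the left by a contraction, so it does not decrease $J$. Hence
$J$ attains its supremum on the compact set $\{s_1=\dots=s_{j+1}=1\}$, at some
matrix $T$, which must be invertible. Let $F=TF^0$.

Let $|a|=1$ and $0<t<1$. Let $A$ multiply $a$ by $\sqrt{1-t}$ and fix $a^\perp$.
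Passing from $T$ to $AT$ increases no singular value and multiplies their product
by $\sqrt{1-t}$. The numerator of $J$ is therefore multiplied by at least
$(1-t)^{1/\ell}$. By maximality and~(\ref{mono}),
$$
(1-t)^{1/\ell}\,\cE(F)\leq\cE(AF)\leq\cE(F)-t\int v_a^2\,d\nu .
$$
Letting $t\to0$ gives $\int v_a^2\,d\nu\leq\cE(F)/\ell$. Rescaling $F$
yields~(\ref{iso}).

Finally, $k'=k+\ell^{-1}\cH(\ph,k)\ph$ is $\cH$-orthogonal to $\ph$, and
$\cH(\ph)<0$. By~(\ref{index}), $\widetilde\cH(k)=\cH(k')\geq0$. $\Box$

\medskip
\noindent{\bf Proof of~(\ref{rank}).} We may assume $F\not\equiv0$. If $\cE(F)=0$,
then $u$ is constant on each connected component of $\{\ph>0\}$.

On a surface, let $b$ be the value of $u$ on one component. For $a\perp b$, the
eigenfunction $f_a$ vanishes on an open set, hence everywhere by unique
continuation. So the span has dimension one.

On a graph, let $K_1,\dots,K_p$ be the components and $\ph_i=\ph{\bf 1}_{K_i}$. The
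span has dimension at most $p$, and we may assume $p\geq2$. Since $HF=0$, we have
$H\ph_i=0$ on $K_i$. Also $H\ph_i<0$ on the outer boundary of $K_i$, which is not
empty. Take $x$ in the outer boundary of $K_1$. For small $\varepsilon>0$, the
function $\psi=\ph_1+\varepsilon{\bf 1}_x$ satisfies $\cH(\psi)<0$.

Suppose $x$ is not adjacent to some $K_i$. Then $\cH(\psi,\ph_i)=\cH(\ph_i)=0$.
By~(\ref{index}), $\cH$ is nonnegative on the $\cH$-orthogonal complement of $\psi$.
By Cauchy--Schwarz, $\cH(\ph_i,\cdot)$ vanishes on that complement. It also vanishes
on $\psi$, so $H\ph_i=0$, a contradiction. Thus $x$ is adjacent to every component,
and $p\leq\Delta$. $\Box$

\section{Multiplicity on graphs with arbitrary conductances}
\label{sec:graph}

We are in the first setting of Section~\ref{sec:trace}. Let $N$ be the number of
bonds.

\begin{theo}
\label{t:graph}
As $N\to\infty$, uniformly in the graph, in $\om$ and in $W$,
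\begin{equation}
\label{graph}
m\leq\Delta+(8+o(1))\,\frac{N}{(\log N)^2}.
\end{equation}
In particular, if the graph has $n\geq2$ vertices, then $m\leq C\Delta n/(\log n)^2$
for a numerical constant $C$.
\end{theo}

\begin{rmk}
Taking $\om=1$ and $W$ constant, we get the multiplicity of the second largest
adjacency eigenvalue. Taking $W(x)=\sum_{x'\sim x}\om(x,x')-\lambda\pi(x)$, we get
that of the spectral gap $\lambda$ of the walk with conductances $\om$ and reversible
measure $\pi$. A star has $m=\Delta-1$, so the first term in~(\ref{graph}) is needed.
\end{rmk}

\begin{rmk}
For adjacency matrices and fixed $\Delta$, Jiang, Tidor, Yao, Zhang and
Zhao~\cite{JTYZZ} proved $m=O(n/\log\log n)$ and asked for the true order. McKenzie,
Rasmussen and Srivastava~\cite{MRS} obtained $n/(\log n)^{1/5-o(1)}$ for the simple
random walk, and so for regular graphs. See~\cite{BB} for improvements in other
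regimes. Haiman, Schildkraut, Zhang and Zhao~\cite{HSZZ} built examples with $m$ of
order $\sqrt{n/\log n}$. They also showed that of order $n/\log\log n$ eigenvalues can
lie within $O(1/\log n)$ of the second one, which is a barrier for the method
of~\cite{JTYZZ}. Theorem~\ref{t:graph} passes this barrier. It does not decide
whether $m=O(n^{1-c})$.
\end{rmk}

The next statement improves the error term $d/\log\log d$ that results
from~\cite{JTYZZ}.

\begin{cor}
\label{c:lines}
Fix $\alpha\in(0,1)$ such that $(1-\alpha)/(2\alpha)$ is not the spectral radius of a
finite graph. Then a family of lines in $\R^d$ with common angle $\arccos\alpha$ has
at most $d+O(d/(\log d)^2)$ members.
\end{cor}

\subsection{Proof of~(\ref{graph})}

We may assume $\ell=m-\Delta\geq N/(\log N)^2$. Take $F$ from Lemma~\ref{l:trace}.
We claim that, for every bond $\{p,q\}$ and every $R>0$,
\begin{equation}
\label{bond}
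\om(p,q)\ph(p)\ph(q)\,|u(p)-u(q)|^2\leq\frac2{R^2}+\frac{4e^{2R}}{\ell}.
\end{equation}
The left-hand sides add up to $\ell$. With $R=\frac12\log\ell-2\log\log\ell$ we get
$\ell\leq(8+o(1))N/(\log\ell)^2$. Since $\log\ell\geq(1-o(1))\log N$, this
is~(\ref{graph}).

To prove~(\ref{bond}), assume that its left-hand side is positive. Let
$\theta=|u(p)-u(q)|$, $a=(u(p)-u(q))/\theta$ and $f=f_a$. Then
$v_a(p)=-v_a(q)=\theta/2$. Let $P$ be the orthogonal projection on the span of
$u(p)$ and $u(q)$, and let $w=|Pu|$. By~(\ref{iso}),
$$
|v_a|\leq w\leq1,\qquad w(p)=w(q)=1,\qquad \cD(w)\leq2,\qquad\int w^2\,d\nu\leq2 .
$$
Put $\chi=(1+R^{-1}\log w)_+$, with $\chi=0$ where $w=0$.

Since $Hf=0$, and since $st(\log s-\log t)^2\leq(s-t)^2$ for $s,t>0$,
$$
\cH(\chi f)=\sum_{\{x,x'\}}\om(x,x')f(x)f(x')\,(\chi(x)-\chi(x'))^2
\leq\frac{\cD(w)}{R^2}\leq\frac2{R^2}.
$$
Taking the absolute value lowers the form at every bond where $f$ changes sign.
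Keeping only the bond $\{p,q\}$, we get
$$
\cH(\chi|f|)\leq\cH(\chi f)-4\om(p,q)|f(p)f(q)|
\leq\frac2{R^2}-\om(p,q)\ph(p)\ph(q)\,\theta^2 .
$$
On the other hand, $\chi$ vanishes where $w\leq e^{-R}$, so
$$
|\cH(\ph,\chi|f|)|=\int\chi|v_a|\,d\nu\leq e^R\int w^2\,d\nu\leq2e^R .
$$
By~(\ref{pos}), $\cH(\chi|f|)\geq-4e^{2R}/\ell$, and~(\ref{bond}) follows. $\Box$

\subsection{Proof of Corollary~\ref{c:lines}}

Let there be $n$ lines. By \cite[Theorem~2.1]{JTYZZ}, one can pick a unit vector on
each of them so that the graph of pairs with inner product $-\alpha$ has maximal
degree bounded in terms of $\alpha$. Let $A$ be its adjacency matrix and
$\lambda=(1-\alpha)/(2\alpha)$.

The Gram matrix is positive semidefinite, has rank at most $d$, and differs from
$2\alpha(\lambda-A)$ by a matrix of rank one. So $A$ has at most one eigenvalue
larger than $\lambda$, and $n\leq d+1+\dim\ker(\lambda-A)$. By assumption, a component
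having $\lambda$ as an eigenvalue has spectral radius larger than $\lambda$. There is
thus at most one such component, and $\lambda$ is its second eigenvalue.
Theorem~\ref{t:graph} gives $n\leq d+O(n/(\log n)^2)$, which implies the claim. $\Box$

\section{Multiplicity on surfaces with an arbitrary metric}
\label{sec:surf}

We turn to the second setting of Section~\ref{sec:trace}.

\begin{theo}
\label{t:surf}
There is a numerical constant $C$ such that, for every smooth Riemannian metric on a
closed orientable surface of genus $g\geq2$, the multiplicity $m$ of the first
positive eigenvalue of the Laplacian satisfies
\begin{equation}
\label{surf}
m\leq\frac{C\,g}{(\log g)^2}.
\end{equation}
\end{theo}

\begin{rmk}
Cheng~\cite{Ch} bounded $m$ by a quadratic function of $g$, and Besson~\cite{Be} by
$4g+3$. The best general bound known to us is S\'evennec's $2g+3$~\cite{Se}. Letrouit
and Machado~\cite{LM} proved $m=O(g/\log\log g)$ when the curvature is negatively
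pinched and the injectivity radius is bounded below. Theorem~\ref{t:surf} removes
both assumptions and improves the rate.
\end{rmk}

\begin{rmk}
Multiplicities of order $\sqrt g$ do occur~\cite{CC}, and this is the order predicted
by Colin de Verdi\`ere~\cite{CdV}. We prove that $m=o(g)$, but we do not reach that
prediction. Unlike~\cite{Se}, we do not allow a potential on $\Sigma$, because we use
that positive solutions of the eigenvalue equation are superharmonic.
\end{rmk}

Here is the plan. We bound the $\nu$-mass of each piece of $\Sigma$ by
$C/(\log\ell)^2$. As in~(\ref{bond}), an eigenfunction cannot change sign with a large
amplitude, since its absolute value, after a logarithmic cut-off, would
contradict~(\ref{pos}). On a small disc this forces all eigenfunctions to be nearly
proportional. A long neck is then handled like a bond joining its two ends. The letters
$c$ and $C$ denote positive numerical constants, and $C_L$ depends on $L$ only.

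\subsection{Discs and necks}

Let $\sigma$ be the metric of curvature $-1$ conformal to the given one. The distance
$d$, the open balls $B(z,t)$ and the injectivity radius $\inj$ refer to $\sigma$. A
{\em solution} is a local solution of the eigenvalue equation of the given metric with
eigenvalue $\lambda$. Recall that Dirichlet integrals and superharmonicity are
conformally invariant.

Call an open set {\em stable} if $\cH(k)\geq0$ for all Lipschitz $k$ with compact
support in it. By~(\ref{index}), of two disjoint open sets at least one is stable.
Let $\varrho(z)$ be the largest $t\in[0,1]$ such that $B(z,t)$ is stable. The function
$\varrho$ is $1$-Lipschitz; let $z_*$ be a point where it is minimal. If
$\varrho(z)<1$, then any two balls around $z$ and $z_*$ with radii larger than
$\varrho(z)$ are unstable, so they intersect. Hence $d(z,z_*)\leq2\varrho(z)$. It
follows that $B(z,r(z))$ is a stable embedded disc, where
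$$
r(z)=\min\{1,\ \inj(z),\ d(z,z_*)/2\}.
$$

For $z\in\Sigma'=\Sigma\setminus\{z_*\}$ and $0<t\leq10$, set
$$
D_z(t)=B(z,t\,r(z)/10).
$$
We equip $\Sigma'$ with the metric $\sigma_*=r^{-2}\sigma$, whose balls are denoted by
$B_*(z,L)$. From now on, areas, gradients and $L^p$ norms refer to $\sigma_*$.

The function $r$ is $1$-Lipschitz. So, in a conformal coordinate centered at $z$ that
maps $D_z(10)$ onto the unit disc, $\sigma_*$ is uniformly comparable to the Euclidean
metric on $D_z(9)$. In particular, $D_z(9)$ is covered by $C$ discs $D_y(1)$ with
$y\in D_z(9)$. By iteration, $B_*(z,L)$ is covered by $C_L$ discs $D_y(1)$ with
$y\in B_*(z,C_L)$.

\begin{df}
A {\em neck} is a conformal embedding of $I\times(\R/2\pi\Z)$ in $\Sigma'$, where $I$ is
an open interval, possibly unbounded, such that $\sigma_*$ lies between $C_0^{-1}$ and
$C_0$ times the flat metric. Here $C_0$ is a numerical constant, large enough for the
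next lemma to hold.
\end{df}

\begin{lm}
\label{l:cover}
$\Sigma'$ is covered by at most $Cg$ discs $D_z(1)$ and at most $Cg$ stable necks.
\end{lm}

The eigenvalue equation may be very degenerate on a disc, since the given metric can
contain any number of traps. We compensate by measuring solutions against a positive
one. As $D_z(10)$ is stable, the first Dirichlet eigenvalue of $D_z(9)$ is larger than
$\lambda$. The Dirichlet problem for the eigenvalue equation is therefore uniquely
solvable on $D_z(t)$ for $t\leq9$, and nonnegative data give a solution that is
positive or identically zero. Fix a positive solution $h_z$ on $D_z(9)$ with
$\inf_{D_z(8)}h_z=1$. Fix also a smooth function $0\leq\zeta_z\leq1$, equal to $1$ on
$D_z(3)$ and supported in $D_z(4)$, whose first two derivatives in the conformal
coordinate are bounded by $C$.

\begin{lm}
\label{l:local}
Let $z\in\Sigma'$, and drop the index $z$.
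\begin{itemize}
\item[(i)] If $f$ is a positive solution on $D(t+1)$, with $1\leq t\leq8$, then
$\|f\|_{L^4(D(t))}\leq C\inf_{D(t)}f$. In particular, $\|h\|_{L^4(D(8))}\leq C$.
\item[(ii)] If $f\in\cV$, then $|f|\leq C\|f\|_{L^2(D(8))}\,h$ on $D(7)$.
\item[(iii)] We have $0\leq\cH(\zeta h)\leq C$. If $k$ is Lipschitz and $|k|\leq Ah$ on
$D(4)$, then $|\cH(k,\zeta h)|\leq CA$.
\item[(iv)] If $f\in\cV$ has a zero in $D(2)$, then
$\|f\|_{L^2(D(1))}\leq C\,|\cH(|f|,\zeta h)|$.
\end{itemize}
\end{lm}

We first deduce the theorem from these two lemmas, which are proved in the last two
subsections.

\subsection{Proof of Theorem~\ref{t:surf}. Step 1: the cut-off}

We may assume that $\ell=m-1$ exceeds a large numerical constant. Take $F$ from
Lemma~\ref{l:trace}, and set
$$
\tau=\ell^{-1/8}\leq\frac12,\qquad R=\log(1/\tau)=\frac18\log\ell .
$$
Let $\chi(s)$ be $0$ for $s\leq\tau^2$, be $1$ for $s\geq\tau$, and be affine in
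$\log s$ in between.

\begin{lm}
\label{l:cut}
Let $|a|\leq1$. Let $w$ be admissible, with $w\geq|v_a|$ and
$\cD(w)+\int w^2\,d\nu\leq L$. Then $\psi=\chi(w)|f_a|$ satisfies, for all
$k\in H^1(\Sigma)$,
\begin{equation}
\label{cut}
|\cH(\psi,k)|\leq\frac{C_L}R\left(\sqrt{\cH(k)_+}+\frac{|\cH(\ph,k)|}{\sqrt\ell}\right).
\end{equation}
\end{lm}

\noindent{\bf Proof.} Since $\cH(f_a,\chi(w)^2f_a)=0$ and $|f_a|\leq\ph w$,
$$
\cH(\psi)=\cH(\chi(w)f_a)=\int f_a^2\,|\nabla\chi(w)|^2\leq\frac{\cD(w)}{R^2}.
$$
By~(\ref{ground}),
$$
\frac{|\cH(\ph,\psi)|}{\sqrt\ell}=\frac1{\sqrt\ell}\int\chi(w)|v_a|\,d\nu
\leq\frac1{\tau^2\sqrt\ell}\int w^2\,d\nu\leq L\ell^{-1/4}\leq\frac{C_L}R .
$$
Thus $\widetilde\cH(\psi)\leq C_L/R^2$. Now write
$\cH(\psi,k)=\widetilde\cH(\psi,k)-\cH(\ph,\psi)\cH(\ph,k)/\ell$ and apply
Cauchy--Schwarz to $\widetilde\cH$, which is nonnegative by~(\ref{pos}). $\Box$

\subsection{Step 2. Eigenfunctions are small near their zeros}

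Define
$$
X=\sup\big\{\|f_a\|_{L^2(D_z(1))}:\ z\in\Sigma',\ |a|\leq1,\
f_a\mbox{ has a zero in }D_z(2)\big\}.
$$
This number is finite, since $F$ is bounded and the discs have area at most $C$.

\begin{lm}
\label{l:osc}
For every $z\in\Sigma'$ and $L>0$ there is a unit vector $b$ such that
\begin{equation}
\label{osc}
|F-\ph b|\leq C_LXh_y\quad\mbox{on }D_y(7),\mbox{ for all }y\in B_*(z,L).
\end{equation}
\end{lm}

\noindent{\bf Proof.} Suppose that $|a|\leq1$ and that $f_a$ has a zero in $B_*(y,L)$.
Join $y$ to this zero by at most $C_L$ points $y_0=y,y_1,\dots$ such that
$D_{y_i}(1)\cap D_{y_{i+1}}(1)$ has area at least $c$. As long as $f_a$ has no zero in
$D_{y_i}(2)$, Lemma~\ref{l:local}(i) gives
$$
\|f_a\|_{L^2(D_{y_i}(1))}\leq C\inf_{D_{y_i}(1)}|f_a|\leq C\|f_a\|_{L^2(D_{y_{i+1}}(1))}.
$$
At the first index for which it has such a zero, the norm is at most $X$. So
$\|f_a\|_{L^2(D_y(1))}\leq C_LX$. Applying this to $C$ discs that cover $D_y(8)$, and
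then using Lemma~\ref{l:local}(ii), we obtain
\begin{equation}
\label{near}
|f_a|\leq C_LXh_y\mbox{ on }D_y(7)\quad\mbox{whenever $f_a$ has a zero in }B_*(y,L).
\end{equation}

Now take $b=u(z)$, and let $\Omega$ be the union of the discs $D_y(7)$ over
$y\in B_*(z,L)$. It is connected and has diameter at most $C_L$. For $a\perp b$ we have
$f_a(z)=0$. Taking the supremum in~(\ref{near}) over such $a$, at each point
separately, gives $|F-f_bb|\leq C_LXh_y$ on $D_y(7)$.

If $f_b$ has a zero in $\Omega$, then (\ref{near}) bounds $f_b$ as well, hence $\ph$,
and~(\ref{osc}) follows. Otherwise $f_b>0$ on $\Omega$, because $f_b(z)=\ph(z)\geq0$.
Then $0\leq\ph-f_b\leq|F-f_bb|$, and~(\ref{osc}) follows again. $\Box$

\medskip
We now show that
\begin{equation}
\label{X}
X\leq C/R .
\end{equation}
Let $|a|\leq1$, and suppose that $f_a$ has a zero in $D_z(2)$. Take $b$ from
Lemma~\ref{l:osc} with $L=1$. By~(\ref{iso}), Lemma~\ref{l:cut} applies to
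$w=(v_a^2+v_b^2)^{1/2}$. Let $\psi=\chi(w)|f_a|$ and $k=\zeta_zh_z$.

The functions $\psi$ and $|f_a|$ differ only where $w<\tau$. At such points
$|f_a|\leq\tau\ph$ and $|u-b|\geq1-v_b\geq1/2$. Therefore, on $D_z(4)$,
$$
\big||f_a|-\psi\big|\leq2\tau|F-\ph b|\leq C\tau Xh_z,\qquad
|\ph-f_b|\leq|F-\ph b|\leq CXh_z .
$$
By Lemma~\ref{l:local}(iii),
$$
|\cH(|f_a|-\psi,k)|\leq C\tau X,\qquad|\cH(\ph,k)|=|\cH(\ph-f_b,k)|\leq CX,
\qquad\cH(k)\leq C.
$$
Lemma~\ref{l:local}(iv) and~(\ref{cut}) now give
$$
\|f_a\|_{L^2(D_z(1))}\leq C\tau X+\frac CR\Big(1+\frac X{\sqrt\ell}\Big).
$$
Take the supremum over $z$ and $a$. For large $\ell$, the terms containing $X$ on the
right can be absorbed on the left, which proves~(\ref{X}).

Combining (\ref{osc}), (\ref{X}) and Lemma~\ref{l:local}(i), we find that for every $z$
and $L$ there is a unit vector $b$ with
\begin{equation}
\label{flat}
\int_{B_*(z,L)}\ph^2|u-b|^2\leq\frac{C_L}{R^2}.
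\end{equation}

\subsection{Step 3. The mass of a disc}

The next inequality serves for both discs and necks. Let $a$ be zero or a unit vector,
and let
$$
S_a(p)=p+(|a\cdot p|-a\cdot p)\,a,\qquad p\in\R^m .
$$
For $a\neq0$ this map folds $\R^m$ onto a half-space. It is $1$-Lipschitz and preserves
norms, and $|\nabla S_a(u)|=|\nabla u|$ almost everywhere on $\{\ph>0\}$.

\begin{lm}
\label{l:cacc}
Let $0\leq\eta\leq1$ be Lipschitz with compact support in a stable set. Let $|b|=1$ and
$Y=S_a(u)-b$. Then
\begin{equation}
\label{cacc}
\nu(\{\eta=1\})\leq\cD(\eta Y)\leq2\int\ph^2|Y|^2|\nabla\eta|^2
+2\,\cH\big(|f_a|,\ph\eta^2\,a\cdot Y\big).
\end{equation}
\end{lm}

\noindent{\bf Proof.} The first inequality follows from $|\nabla Y|=|\nabla u|$. For the
second, note that $\ph S_a(u)=F+(|f_a|-f_a)a$ and $S_a(u)\cdot Y=|Y|^2/2$. Pair
$\ph S_a(u)$ with $\ph\eta^2Y$ coordinate by coordinate, and use the polarized form
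of~(\ref{ground}):
\begin{align*}
\cH\big(|f_a|,\ph\eta^2a\cdot Y\big)
&=\cD(Y,\eta^2Y)-\frac12\int\eta^2|Y|^2\,d\nu\\
&=\cD(\eta Y)-\int\ph^2|Y|^2|\nabla\eta|^2-\frac12\int\eta^2|Y|^2\,d\nu .
\end{align*}
Stability, applied to each coordinate of $\ph\eta Y$, gives
$\int\eta^2|Y|^2\,d\nu\leq\cD(\eta Y)$. The lemma follows. $\Box$

\medskip
Take $a=0$, and take $\eta$ equal to $1$ on $D_z(1)$ and supported in $D_z(2)$, with
$|\nabla\eta|\leq C$. Then (\ref{flat}) and~(\ref{cacc}) give
\begin{equation}
\label{disc}
\nu(D_z(1))\leq\frac C{R^2},\qquad\mbox{and hence}\qquad
\nu(B_*(z,L))\leq\frac{C_L}{R^2}.
\end{equation}

\subsection{Step 4. The mass of a neck}

Consider a stable neck $I\times(\R/2\pi\Z)$, and write $A[s,t]$ for the band lying over
$[s,t]$. A band of length at most $4$ has diameter at most $C$. By~(\ref{disc}), its
mass is at most $C/R^2$. We claim that
\begin{equation}
\label{neck}
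[s-2,t+2]\subset I\ \mbox{ and }\ \nu(A[s,t])\leq1
\quad\Longrightarrow\quad\nu(A[s,t])\leq\frac C{R^2}.
\end{equation}

By~(\ref{flat}), there are unit vectors $b$ and $b'$ with
\begin{equation}
\label{ends}
\int_{A[s-2,s]}\ph^2|u-b|^2+\int_{A[t,t+2]}\ph^2|u-b'|^2\leq\frac C{R^2}.
\end{equation}
Let $a=(b-b')/|b-b'|$, with $a=0$ if $b=b'$. Then $S_a(b)=S_a(b')=b$, so
$Y=S_a(u)-b$ is small at both ends of the band. Let $\eta$ be the function of the first
coordinate that equals $1$ on $[s,t]$, vanishes outside $[s-1,t+1]$, and is affine on
the two remaining intervals. By~(\ref{ends}),
\begin{equation}
\label{side}
\int\ph^2|Y|^2|\nabla\eta|^2\leq C/R^2 .
\end{equation}

It remains to bound $\cH(|f_a|,k)$, where $k=\ph\eta^2a\cdot Y$. Define $\eta_1$ like
$\eta$, but equal to $1$ on $[s-1,t+1]$ and vanishing outside $[s-2,t+2]$. Let $P$ be
the orthogonal projection on the span of $b$ and $b'$, and put
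$$
w=\eta_1+(1-\eta_1)|Pu| .
$$
Then $w\geq|Pu|\geq|v_a|$ and
$$
\nabla w=(1-|Pu|)\nabla\eta_1+(1-\eta_1)\nabla|Pu| .
$$
Since $0\leq1-|Pu|\leq\min\{|u-b|,|u-b'|\}$, we get $\cD(w)\leq C$ from (\ref{iso})
and~(\ref{ends}). Also $\int w^2\,d\nu\leq\nu(A[s-2,t+2])+2\leq C$. So
Lemma~\ref{l:cut} applies. As $w=1$ on the support of $k$, we have
$\cH(|f_a|,k)=\cH(\psi,k)$. By (\ref{ground}) and~(\ref{side}),
$$
\cH(k)\leq\cD(\eta^2Y)\leq2\cD(\eta Y)+\frac C{R^2},\qquad
|\cH(\ph,k)|\leq2\nu(A[s-1,t+1])\leq C .
$$
Inserting (\ref{cut}) and~(\ref{side}) in~(\ref{cacc}), we obtain
$$
\cD(\eta Y)\leq\frac C{R^2}+\frac CR\sqrt{\cD(\eta Y)} .
$$
Hence $\nu(A[s,t])\leq\cD(\eta Y)\leq C/R^2$, which is~(\ref{neck}).

The mass $\nu(A[s,t])$ is continuous in $t$ and vanishes for $t=s$. For large $\ell$
the bound in~(\ref{neck}) is less than $1$, so the assumption $\nu(A[s,t])\leq1$ can be
dropped. Adding at most two end bands, we see that the whole neck has mass at most
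$C/R^2$.

The point $z_*$ has no mass. By~(\ref{iso}), Lemma~\ref{l:cover} and~(\ref{disc}),
$$
\ell=\nu(\Sigma)\leq\frac{Cg}{(\log\ell)^2}.
$$
Either $\ell\leq\sqrt g$ or $\log\ell\geq\frac12\log g$, and in both cases~(\ref{surf})
follows. $\Box$

\subsection{Proof of Lemma~\ref{l:cover}}

We use the collar theorem in the following form \cite[Theorems~4.1.1 and~4.1.6]{Bu}.
There are at most $3g-3$ simple closed geodesics of length $l\leq2\,{\rm arcsinh}\,1$.
They have disjoint collars, in which
$$
\sigma=dt^2+\rho(t)^2d\vartheta^2,\qquad\rho(t)=\frac l{2\pi}\cosh t,\qquad
\sinh|t|\,\sinh(l/2)<1,
$$
and $\sinh(\inj)=\sinh(l/2)\cosh t$. Outside the collars, $\inj\geq{\rm arcsinh}\,1$.

Let $r_0=\min\{1,\inj\}$. In a collar, $r_0$ is comparable to $\rho$. So, in the
conformal coordinate given by $ds=dt/\rho$, the metric $r_0^{-2}\sigma$ is comparable
to the flat one. Moreover $|d\log\rho/ds|=|\rho'(t)|\leq C$.

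Let $B_0=B(z_*,r_0(z_*)/2)$. Since $r_0$ is $1$-Lipschitz, we have
$r=d(\cdot,z_*)/2$ on $B_0$, and $r_0/6\leq r\leq r_0$ outside $B_0$. In polar
coordinates on $B_0$, $\sigma=dt^2+\sinh^2t\,d\vartheta^2$ with $t<1/2$. Hence
$B_0\setminus\{z_*\}$ is a neck.

Any two points of $B_0$ are joined in $B_0$ by a path of length at most $2$ for
$r_0^{-2}\sigma$. So the circles of a given collar that meet $B_0$ lie in one band of
flat length at most $C$ if $B_0$ is contained in the collar, and in two such end bands
otherwise. Removing these bands leaves at most two necks in each collar.

The points not yet covered lie outside $B_0$, and they are of two kinds. Those outside
the collars have $r\geq c$. Since the $\sigma$-area of $\Sigma$ is $4\pi(g-1)$, a maximal
separated subset yields $Cg$ discs $D_z(1)$ covering them. The others lie in a removed
band. There $\rho$ varies by a bounded factor and, at these points, $r\geq c\rho$. So
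$C$ discs suffice for each band.

Finally we make the necks stable. If a neck is not stable, let $s_0$ be the infimum of
those $s_1$ for which its part $\{s<s_1\}$ is unstable. Then $\{s<s_0\}$ is stable. So
is $\{s>s_0\}$, since each of its compact subsets lies in some $\{s>s_1\}$ with
$s_1>s_0$, and this set is disjoint from an unstable one. The circle $\{s=s_0\}$, if
it belongs to the neck, has diameter at most $C$ and is covered by $C$ discs. $\Box$

\subsection{Proof of Lemma~\ref{l:local}}

We work in the conformal coordinate, with the Euclidean metric.

(i) Positive solutions are superharmonic. The weak Harnack inequality states that a
nonnegative superharmonic function on a planar disc $4B$ satisfies
$(|2B|^{-1}\int_{2B}f^p)^{1/p}\leq C_p\inf_Bf$ for every finite $p\geq1$
\cite[Theorem~8.18]{GT}. A chain of overlapping discs gives~(i).

\medskip
In the remaining parts we use that $h\geq1$ on $D(8)$, and that
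\begin{equation}
\label{htr}
\cH(hU,hV)=\int h^2\,\nabla U\cdot\nabla V
\end{equation}
for $U\in H^1(D(8))$ and $V\in H^1_0(D(8))$. If $f$ is a solution, then $U=f/h$ solves
${\rm div}(h^2\nabla U)=0$ and obeys the maximum principle.

\medskip
(ii) Testing this equation with $\eta^2U$, for a cut-off $\eta$, gives
$$
\int_{D(7.5)}(|\nabla U|^2+U^2)\leq C\int_{D(8)}h^2U^2=C\int_{D(8)}f^2 .
$$
We conclude by Lebesgue's classical argument. For some $t\in(7,7.5)$, the $H^1$ norm of
$U$ on the circle $\partial D(t)$ is at most $C\|f\|_{L^2(D(8))}$. This bounds $|U|$ on
the circle, and then on $D(7)$ by the maximum principle.

\medskip
(iii) By~(\ref{htr}) and~(i), $\cH(\zeta h)=\int h^2|\nabla\zeta|^2\in[0,C]$. Testing
${\rm div}\nabla h\leq0$ with $\eta^2/h$ gives $\int_{D(4)}|\nabla\log h|^2\leq C$.
With~(i) and Cauchy--Schwarz, we get $\int_{D(4)}h|\nabla h|\leq C$. The claim now
follows from
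$$
\cH(k,\zeta h)=-\int k\,\big(h\,{\rm div}\nabla\zeta+2\nabla h\cdot\nabla\zeta\big).
$$

(iv) We first note that every positive solution $f_0$ on $D(3)$ satisfies
\begin{equation}
\label{harnack}
\sup_{D(2)}f_0/h\leq C\inf_{D(2)}f_0/h .
\end{equation}
Indeed, let $U=f_0/h$ and test its equation with $\eta^2/U$. This gives
$$
\int_{D(2.5)}|\nabla\log U|^2\leq C\int_{D(3)}h^2\leq C .
$$
So $\log U$ has oscillation at most $C$ on some circle $\partial D(t)$ with $2<t<2.5$,
and the maximum principle gives~(\ref{harnack}).

Let $k_\pm$ be the solutions on $D(3)$ whose boundary values are the positive and
negative parts $f_\pm$ of $f$. Then $f=k_+-k_-$. At a zero of $f$ in $D(2)$, the ratios
$k_+/h$ and $k_-/h$ take a common value $t\geq0$. If $t=0$, then $f=0$ on $D(3)$ and we
are done. Otherwise, by~(\ref{harnack}),
$$
c_1th\leq k_\pm\leq Cth\quad\mbox{on }D(2),
$$
for a numerical constant $c_1>0$. In particular, $\|f\|_{L^2(D(1))}\leq Ct$.

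The function $k=\min\{k_+,k_-\}=k_+-f_+$ belongs to $H^1_0(D(3))$, and so does
$V=\min\{k/h,c_1t\}$. Moreover $V=c_1t$ on $D(2)$. By~(\ref{htr}) and the Poincar\'e
inequality,
$$
-\cH(f_+,hV)=\cH(k,hV)=\int h^2|\nabla V|^2\geq ct^2 .
$$
The positive part of a solution is a subsolution, so $-\cH(f_+,\cdot)$ is nonnegative
on nonnegative functions. Since $hV\leq c_1t\,\zeta h$, we get
$$
ct^2\leq-c_1t\,\cH(f_+,\zeta h)=-\frac{c_1t}2\,\cH(|f|,\zeta h).
$$
Thus $t\leq C|\cH(|f|,\zeta h)|$, which proves~(iv). $\Box$

\begin{thebibliography}{99}

\bibitem{BB} I.~Balla and M.~Buci\'c, Equiangular lines via improved eigenvalue
multiplicity, preprint (2024).

\bibitem{Be} G.~Besson, Sur la multiplicit\'e de la premi\`ere valeur propre des
surfaces riemanniennes, {\em Ann. Inst. Fourier} {\bf 30} (1980).

\bibitem{Bu} P.~Buser, {\em Geometry and Spectra of Compact Riemann Surfaces},
Birkh\"auser, 1992.

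\bibitem{Ch} S.-Y.~Cheng, Eigenfunctions and nodal sets, {\em Comment. Math. Helv.}
{\bf 51} (1976).

\bibitem{CC} B.~Colbois and Y.~Colin de Verdi\`ere, Sur la multiplicit\'e de la
premi\`ere valeur propre d'une surface de Riemann \`a courbure constante,
{\em Comment. Math. Helv.} {\bf 63} (1988).

\bibitem{CdV} Y.~Colin de Verdi\`ere, Construction de laplaciens dont une partie finie
du spectre est donn\'ee, {\em Ann. Sci. \'Ecole Norm. Sup.} {\bf 20} (1987).

\bibitem{FM} L.~R.~G.~Fontes and P.~Mathieu, On symmetric random walks with random
conductances on $\Z^d$, {\em Probab. Theory Related Fields} {\bf 134} (2006);
arXiv:math/0403134.

\bibitem{Fo} J.~Forster, A linear lower bound on the unbounded error probabilistic
communication complexity, {\em J. Comput. System Sci.} {\bf 65} (2002).

\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, {\em Elliptic Partial Differential
Equations of Second Order}, second edition, Springer, 1983.

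\bibitem{HSZZ} M.~Haiman, C.~Schildkraut, S.~Zhang and Y.~Zhao, Graphs with high second
eigenvalue multiplicity, {\em Bull. London Math. Soc.} {\bf 54} (2022).

\bibitem{HLS} H.~van der Holst, L.~Lov\'asz and A.~Schrijver, The Colin de Verdi\`ere
graph parameter, in {\em Graph Theory and Combinatorial Biology}, Bolyai Soc. Math.
Stud. {\bf 7} (1999).

\bibitem{JTYZZ} Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang and Y.~Zhao, Equiangular lines with
a fixed angle, {\em Ann. of Math.} {\bf 194} (2021).

\bibitem{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan, Multiway spectral partitioning
and higher-order Cheeger inequalities, {\em J. ACM} {\bf 61} (2014).

\bibitem{LM} C.~Letrouit and S.~Machado, Maximal multiplicity of Laplacian eigenvalues in
negatively curved surfaces, {\em Geom. Funct. Anal.} {\bf 34} (2024).

\bibitem{MRS} T.~McKenzie, P.~M.~R.~Rasmussen and N.~Srivastava, Support of closed walks
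and second eigenvalue multiplicity of graphs, {\em Proc. 53rd ACM Symposium on Theory of
Computing} (2021).

\bibitem{Se} B.~S\'evennec, Multiplicity of the second Schr\"odinger eigenvalue on closed
surfaces, {\em Math. Ann.} {\bf 324} (2002).

\end{thebibliography}

\end{document}
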